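\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.9cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Po}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}{{p^\ast}}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newenvironment{enumroman}{\begin{enumerate}
\renewcommand{\theenumi}{$(\roman{enumi})$}
\renewcommand{\labelenumi}{$(\roman{enumi})$}}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Infinitely many solutions of critical $p$-Laplacian problems in low dimensions}
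\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Br\'ezis-Nirenberg problem for the $p$-Laplacian in an arbitrary smooth bounded domain has infinitely many solutions for every $\lambda < \lambda_1$ at which the Sobolev quotient falls below the best Sobolev constant, provided that $N(N-p) < p^2(N-1)$. This condition holds for all $N \le p^2 + p - 1$, and in particular in the critical dimensions $N < p^2$. When $N \ge p^2$, every $\lambda \in (0,\lambda_1)$ is covered. In general domains infinitely many solutions were known only for $N > p^2 + p$. The proof combines a minimax over chains of bubbles along the boundary with an energy quantization estimate that is uniform in the number of bubbles.
\end{abstract}

\section{Introduction and main results}

What is known about the number of solutions of an elliptic problem with critical growth depends heavily on the dimension. Throughout, $\Omega \subset \R^N$, $N \ge 2$, is a smooth bounded domain. For $N \ge 3$, the model problem is
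\begin{equation} \label{1.1}
- \Delta u = \lambda u + |u|^{2^\ast - 2}\, u \ \text{ in } \Omega, \qquad u = 0 \ \text{ on } \partial \Omega,
\end{equation}
where $2^\ast = 2N/(N-2)$. Br\'ezis and Nirenberg \cite{BN} found a positive solution for all $\lambda$ between $0$ and the first eigenvalue when $N \ge 4$. Devillanova and Solimini \cite{DS} obtained infinitely many solutions for all $\lambda > 0$ when $N \ge 7$, by means of a compactness theorem that is restricted to these dimensions. In a ball the same conclusion is due to Fortunato and Jannelli \cite{FJ} for $N \ge 4$ and to Sun et al.\ \cite{SWY} for $N = 3$. For general domains of dimension $N \le 6$, the results in the literature give finitely many solutions for a fixed $\lambda$ (see Cerami et al.\ \cite{CFS} and Clapp and Weth \cite{CW}).

The quasilinear counterpart of \eqref{1.1} is
\begin{equation} \label{1.2}
\left\{\begin{aligned}
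- \Delta_p\, u & = \lambda\, |u|^{p-2}\, u + |u|^{\ps - 2}\, u && \text{in } \Omega\\
u & = 0 && \text{on } \partial \Omega,
\end{aligned}\right.
\end{equation}
where $1 < p < N$ and $\ps = Np/(N-p)$. Denote by $\lambda_1$ the first Dirichlet eigenvalue of $-\Delta_p$. A positive solution exists for $N \ge p^2$ and $0 < \lambda < \lambda_1$ by Garc\'{\i}a Azorero and Peral Alonso \cite{GP}, Egnell \cite{E}, and Guedda and V\'eron \cite{GV}. Cao et al.\ \cite{CPY} proved that there are infinitely many solutions for all $\lambda > 0$ when $N > p^2 + p$. For $N \ge p^2$, Mercuri and Perera \cite{MP} obtained a finite number of solutions depending on $N$.

Less is known in the critical dimensions $N < p^2$. Perera et al.\ \cite{PSY} proved a bifurcation and multiplicity theorem that holds in all dimensions. Below the first eigenvalue it gives one pair of solutions when
\begin{equation} \label{1.3}
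\lambda_1 - \frac{S}{|\Omega|^{p/N}} < \lambda < \lambda_1,
\end{equation}
where $S$ is the best Sobolev constant. More generally, set
\[
S_\lambda = \inf_{u \in W^{1,p}_0(\Omega) \setminus \set{0}} \frac{\norm[p]{\nabla u}^p - \lambda \norm[p]{u}^p}{\norm[\ps]{u}^p}, \qquad \lambda_\ast = \inf \set{\lambda > 0 : S_\lambda < S}.
\]
For $\lambda_\ast < \lambda < \lambda_1$ we have $0 < S_\lambda < S$, and $S_\lambda$ is attained by a positive solution of \eqref{1.2}, called a ground state. One has $\lambda_\ast = 0$ when $N \ge p^2$ (see \cite{GV}), and testing with the first eigenfunction shows that $\lambda_\ast \le \lambda_1 - S/|\Omega|^{p/N}$ always. For $N < p^2$ the threshold $\lambda_\ast$ was studied by Angeloni and Esposito \cite{AE}.

The purpose of this paper is to show that, in low dimensions and without any symmetry, problem \eqref{1.2} has infinitely many solutions throughout this range of $\lambda$. Let
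\[
\Phi(u) = \int_\Omega \left[\frac{1}{p}\, |\nabla u|^p - \frac{\lambda}{p}\, |u|^p - \frac{1}{\ps}\, |u|^{\ps}\right] dx, \quad u \in W^{1,p}_0(\Omega)
\]
be the associated energy.

\begin{theorem} \label{T1}
Assume that $1 < p < N$ and
\begin{equation} \label{1.4}
N(N-p) < p^2\, (N-1).
\end{equation}
If $\lambda_\ast < \lambda < \lambda_1$, then problem \eqref{1.2} has infinitely many pairs of solutions, with distinct energies. More precisely, there is a constant $C$ such that, for every sufficiently large power $k$ of $2$, there are a solution $u_k$ and an integer $0 \le n_k \le k$ with
\begin{equation} \label{1.5}
0 < \Phi(u_k) - \frac{1}{N}\, \big(S_\lambda^{N/p} + n_k\, S^{N/p}\big) \le C\, k^{1-N}.
\end{equation}
\end{theorem}

The convex quadratic $N(N-p) - p^2(N-1)$ is negative at $N = p$ and at $N = p^2 + p - 1$, so \eqref{1.4} holds for all $N \le p^2 + p - 1$. Together with \cite{CPY}, this leaves at most one dimension for each $p$.

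\begin{corollary} \label{C1}
Let $1 < p < N$.
\begin{enumroman}
\item If $N \ge p^2$ and $N$ is not the integer part of $p^2 + p$, then problem \eqref{1.2} has infinitely many solutions for every $\lambda \in (0,\lambda_1)$.
\item If $N < p^2$, then problem \eqref{1.2} has infinitely many solutions for every $\lambda \in (\lambda_\ast,\lambda_1)$, in particular whenever \eqref{1.3} holds.
\end{enumroman}
\end{corollary}

For $p = 2$, condition \eqref{1.4} means $N = 3, 4, 5$. The solution $u_k$ changes sign exactly when $n_k \ge 1$. This is the case for all large $k$ unless the energies of positive solutions accumulate at the ground state level. We do not claim that $\Phi(u_k) \to \infty$, and our method does not cover $\lambda \ge \lambda_1$ or $\lambda \le \lambda_\ast$.

To prove Theorem \ref{T1} we add to a negative ground state $k$ positive bubbles placed along curves that sweep out the boundary. This produces a minimax level that exceeds $(S_\lambda^{N/p} + k\, S^{N/p})/N$ by at most $C k^{1-N}$. There are two obstacles. Palais-Smale sequences at such levels may develop sign-changing bubbles, whose energies are unknown. Moreover, the topology of the family is lost if the bubbles are free to cross the interior of $\Omega$. In Section \ref{S3} we prevent both by a penalization, using two inequalities proved in Section \ref{S2}. The main work, in Section \ref{S4}, is to show that the penalization is inactive at the resulting solution. This requires estimates that do not depend on the number of bubbles. No finite dimensional reduction and no nondegeneracy of the ground state are used.

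Solutions made of a fixed profile and a ring of bubbles of the opposite sign were constructed for the Yamabe equation, using symmetry, by del Pino et al.\ \cite{DMPP}. The device of distinguishing solutions by their energies modulo the energy of a bubble, as in \eqref{1.5}, was used by Wang and Zhang \cite{WZ} for positive solutions of the semilinear Neumann problem. Further sources are indicated in Remarks \ref{R3} and \ref{R4}.

\section{Two stability inequalities} \label{S2}

From now on \eqref{1.4} holds and $\lambda_\ast < \lambda < \lambda_1$. We write $W = W^{1,p}_0(\Omega)$, $u^\pm = \max \set{\pm u,0}$, $d = \dist(\cdot,\partial \Omega)$, and
\[
p' = \frac{p}{p-1}, \quad b = \frac{N-p}{p}, \quad \alpha = \frac{N-p}{p-1}, \quad m = S^{N/p}, \quad m_0 = S_\lambda^{N/p} < m.
\]
Positive constants $c, C$ depend only on $N, p, \Omega, \lambda$ unless otherwise stated, and $A \approx B$ means $cB \le A \le CB$. Condition \eqref{1.4} implies $\ps > p + 1$, and it is equivalent to $1 - p/N < p/\alpha$. We fix $\theta$ with
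\[
1 - p/N < \theta < \min \set{1,p/\alpha}, \qquad \text{and set } \kappa = \theta + p/N - 1 > 0.
\]
Let $U(x) = (1 + \gamma_0 |x|^{p'})^{-b}$, with $\gamma_0$ chosen so that $-\Delta_p U = U^{\ps - 1}$, and let $U_\mu = \mu^{-b}\, U(\cdot/\mu)$. Then $\int |\nabla U|^p = \int U^\ps = m$, and the value of $U_\mu$ at radius $r$ is $U_\mu(r) \approx \mu^{\alpha/p} (\mu + r)^{-\alpha}$. Let $\Phi_0$ be the functional $\Phi$ with $\lambda = 0$, and define the deficits
\[
\D_\lambda(v) = \norm[p]{\nabla v}^p - \lambda \norm[p]{v}^p - S_\lambda \norm[\ps]{v}^p, \qquad \D_0(v) = \norm[p]{\nabla v}^p - S \norm[\ps]{v}^p.
\]
The first lemma bounds the set where an almost minimizer is small, linearly in its deficit.

\begin{lemma} \label{L21}
There are $a_0 > 0$ and $\varphi \in C^1(\overline{\Omega})$ with $\varphi \approx d$ such that the following holds. If $v \in W$, $v \ge 0$, $m_0/2 \le \int v^\ps \le 2 m_0$, and $a := \D_\lambda(v) \le a_0$, then
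\[
\int_{\set{v \le \varphi}} \big(1 + |\nabla v|^p\big)\, dx \le C a.
\]
\end{lemma}

\begin{proof}
By the definition of $S_\lambda$,
\begin{equation} \label{2.1}
\norm[p]{\nabla w}^p \ge \norm[p]{\nabla v}^p - a \quad \text{for all } w \in W \text{ with } w \ge v.
\end{equation}
Recall that
\[
\mathcal B(\xi,\xi') := |\xi|^p - |\xi'|^p - p\, |\xi'|^{p-2} \xi' \cdot (\xi - \xi') \ge c\, (|\xi| + |\xi'|)^{p-2}\, |\xi - \xi'|^2.
\]
Let $\bar v$ minimize $\norm[p]{\nabla w}$ among all $w \ge v$ in $W$. Then $\bar v$ is $p$-superharmonic, and the variational inequality and \eqref{2.1} give $\int \mathcal B(\nabla v,\nabla \bar v) \le a$. Both functions are bounded in $W$, so $\norm[p]{\nabla (\bar v - v)}^{\max \set{2,p}} \le Ca$. Since $\ps > \max \set{2,p}$,
\begin{equation} \label{2.2}
\int_\Omega (\bar v - v)^\ps \le Ca.
\end{equation}
For small $a_0$ we have $\lambda \norm[p]{v}^p \ge (S - S_\lambda) \norm[\ps]{v}^p - a \ge c$. Hence $v \ge c$ on a subset of $\set{d \ge c}$ of measure at least $c$. By the weak Harnack inequality \cite{T}, $\bar v \ge c_0 > 0$ on a fixed ball $B_0 \Subset \Omega$.

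Let $\varphi_0 \in W$ solve $-\Delta_p\, \varphi_0 = c_1 \mathbf 1_{B_0}$, with $c_1 > 0$ so small that $\varphi_0 \le c_0/2$. Then $\varphi_0 \in C^1(\overline \Omega)$ and $\varphi_0 \approx d$. Put $z = (\varphi_0 - v)^+$. Taking $w = \max \set{v,\varphi_0}$ in \eqref{2.1} and using \eqref{2.2}, we get
\[
\int_{\set{z > 0}} \mathcal B(\nabla v,\nabla \varphi_0) \le a + p\, c_1 \int_{B_0} z \le a + C\, |\set{\bar v - v \ge c_0/2}| \le Ca.
\]
As $\nabla \varphi_0$ is bounded, $g_\eps = (|\nabla z| - \eps)^+$ satisfies $\int g_\eps^p \le C_\eps\, a$ for each $\eps > 0$. The extension of $z$ by zero vanishes on a fixed proportion of $B(x,2d(x))$. Therefore $z \le C d\, \mathcal M(|\nabla z|) \le C d\, (\eps + \mathcal M g_\eps)$ a.e., where $\mathcal M$ is the Hardy-Littlewood maximal operator. For a small fixed $\eps$ it follows that $\mathcal M g_\eps \ge c$ on $\set{v \le \varphi_0/2}$. This set thus has measure at most $Ca$, and $|\nabla v| \le C + g_\eps$ on it. Take $\varphi = \varphi_0/2$.
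\end{proof}

The second lemma is a variant of the Sobolev inequalities with remainder in Egnell et al.\ \cite{EPT}.

\begin{lemma} \label{L22}
If $w \in W$, $w \ge 0$, $\int w^\ps = m$, and $|\set{w > 0}| \le A$, then
\[
\norm[p]{w}^p \le C A^{p/N}\, \D_0(w)^\theta \le C A^\kappa \big(A + \D_0(w)\big).
\]
\end{lemma}

\begin{proof}
The second inequality is Young's. For the first, by symmetrization and scaling we may assume that $w \in W^{1,p}_0(B_1)$ and $A = |B_1|$, and by H\"older's inequality that $t_0 := \D_0(w)^{1/p} \le 1$. Let $q = \int w^{\ps - 1} \le C$. The Sobolev inequality for $w + t_0 \min \set{1,|x|^{-\alpha}}$ gives $c\, t_0\, q \le \D_0(w) + C t_0^p$, so $q \le C t_0^{p-1}$. For $t \ge t_0$ we have $S \norm[\ps]{(w-t)^+}^p \ge \int [(w-t)^+]^\ps \ge m - \ps t q$. Hence
\[
S\, t^p\, |\set{w > t}|^{p/\ps} \le \int_{\set{w < t}} |\nabla w|^p \le \D_0(w) + \ps t q \le C\, t\, t_0^{p-1}.
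\]
So $|\set{w > t}| \le C\, (t_0/t)^{N/\alpha}$ for all $t > 0$. Also $|\set{w > t}| \le C \min \{1,t^{-\ps}\}$. The number $\sigma = p \alpha \theta/N$ is less than $1$: use $\theta < 1$ if $N < p^2$, and $\theta < p/\alpha$ otherwise. Thus
\[
|\set{w > t}| \le C\, (t_0/t)^{p\theta} \min \{1,t^{-\ps}\}^{1 - \sigma}.
\]
Multiply by $t^{p-1}$ and integrate. The integral converges at $0$ since $\theta < 1$, and at infinity since $\theta < p/\alpha$.
\end{proof}

\section{A penalized minimax theorem} \label{S3}

In this section we construct Palais-Smale sequences for small perturbations of $\Phi$. Fix $d_0 > 0$ such that $d$ and the nearest point projection $\pi$ onto $\partial \Omega$ are smooth on $\set{d \le 10 d_0}$. Let $\chi$ be a smooth nondecreasing function of $d$, equal to $0$ for $d \le d_0$ and to $1$ for $d \ge 2d_0$. Set
\[
\Psi_1(u) = \int_\Omega (u^-)^\ps - m_0, \qquad \Psi_2(u) = \int_\Omega \chi\, (u^+)^\ps, \qquad c_k = \frac{m_0 + km}{N}.
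\]
We fix $\delta \in (0,m)$. The constants in this section may depend on $\delta$.

\begin{theorem} \label{T3}
For every large power $k$ of $2$ there are $t_1 \in \R$ and $t_2 \ge 0$ with $|t_1| + t_2 \le Ck^{1-N}$, and a bounded sequence $(u_j) \subset W$ with $|\Psi_1(u_j)| \le \delta$ and $\Psi_2(u_j) \le \delta$, such that
\[
\Big(\Phi + \frac{t_1}{\ps}\, \Psi_1 + \frac{t_2}{\ps}\, \Psi_2\Big)'(u_j) \to 0, \qquad c_k < \lim \Phi(u_j) \le c_k + Ck^{1-N}.
\]
Moreover, $t_1 = 0$ unless $\liminf |\Psi_1(u_j)| \ge \delta/2$.
\end{theorem}

Let $M$ be a component of $\partial \Omega$. Triangulate $M$ smoothly, send the vertices to points of $\R^{N-2}$ in general position, and extend affinely on simplices. We obtain a continuous map $g : M \to \R^{N-2}$, constant if $N = 2$, whose fibers meet each simplex in at most a segment. So each fiber is covered by $C/\ell$ sets of diameter $\ell$, for all $\ell \le 1$. Inside one top-dimensional simplex we fix a chart, identified with a neighborhood of the closed unit ball of $\R^{N-1}$, in which $g$ is, up to a constant factor and a translation, the projection $x = (x',x_{N-1}) \mapsto x'$.

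Let $u_0 \in C^1(\overline \Omega)$ be a ground state, so that $\int u_0^\ps = m_0$, and let $\zeta(t) = \min \set{1,(t-1)^+}$. Let $J$ be a compact interval centered at $1$ on which $s^{\ps - p} < \ps/p$ and $m\, |s^\ps - 1| < \delta/4$. For $x \in M^k$, $s = (s_0,\dots,s_k) \in J^{k+1}$ and small $r > 0$, put
\[
\mu = r^{1 + N/\alpha}, \qquad y_i = x_i + 2r\, \nabla d(x_i), \qquad V_i = \big(U_\mu(\cdot - y_i) - U_\mu(r)\big)^+,
\]
\[
\gamma(x,s,r) = \max_{1 \le i \le k} s_i V_i - s_0\, \zeta\Big(\min_i \frac{|\cdot - x_i|}{3r}\Big)\, u_0.
\]
The two terms are the positive and negative parts of $\gamma$. The map $\gamma$ is continuous into $W$ and invariant under permutations of the pairs $(x_i,s_i)$.

\begin{lemma} \label{L32}
There is $L > 0$ such that, for large $k$ and $0 < r \le L/k$, the function $u = \gamma(x,s,r)$ satisfies $|\Psi_1(u)| \le \delta/2$, $\Psi_2(u) = 0$, and $\Phi(u) \le c_k + Ckr^N$. Moreover, $\Phi(u) < c_k$ in each of the following cases:
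\begin{enumroman}
\item some $s_i$ is an endpoint of $J$;
\item $x_i = x_j$ for some $i \ne j$;
\item $r = L/k$ and $g(x_1) = \dots = g(x_k)$.
\end{enumroman}
\end{lemma}

\begin{proof}
The constants below do not depend on $L$. Since $u_0 \le Cd$, the function $u^-$ is uniformly Lipschitz, and it differs from $s_0 u_0$ on a set of measure at most $Ckr^N$. This gives the bound on $\Psi_1$ and $\Phi(u^-) \le \Phi(s_0 u_0) + Ckr^N$. Clearly $\Psi_2(u) = 0$. Next, $\int |\nabla V_i|^p \le m$ and
\[
\int V_i^\ps \ge m - \ps\, U_\mu(r) \int U_\mu^{\ps - 1} \ge m - C (\mu/r)^\alpha = m - Cr^N,
\]
so $\Phi_0(s_i V_i) \le \Phi_0(s_i U) + Cr^N$. With $v_i = \min \set{s_i V_i,\max_{j < i} s_j V_j}$ we have
\[
\Phi(u^+) \le \Phi_0(u^+) = \sum_{i \ge 1} \Phi_0(s_i V_i) - \sum_{i \ge 2} \Phi_0(v_i),
\]
and $\Phi_0(v_i) \ge c \norm[\ps]{v_i}^p$ by the Sobolev inequality and the choice of $J$. Suppose that $|y_i - y_j| \le \ell$ for some $j < i$, where $\mu \le \ell \le r/C$. Then $v_i \ge c\, U_\mu(\ell)$ on $B(y_i,\ell)$, and so $\Phi_0(v_i) \ge c\, (\mu/\ell)^\alpha$.

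The functions $\Phi(s u_0)$ and $\Phi_0(sU)$ have strict maxima $m_0/N$ and $m/N$ at $s = 1$, and $kr^N \to 0$. This proves the upper bound and case $(i)$. Case $(ii)$ follows by taking $\ell = \mu$. In case $(iii)$, cover the fiber by $k/2$ sets of diameter $C/k$. At least $k/2$ indices $i$ then have some $j < i$ with $|y_i - y_j| \le C/k$. Hence $\Phi(u) \le c_k + (C - cL^\alpha)\, k r^N < c_k$ if $L$ is large.
\end{proof}

Now fix a power $k$ of $2$, and view $1,\dots,k$ as the leaves of a complete binary tree. For an inner vertex $v$ at depth $|v|$, let $h_v(i)$ be $1$ or $-1$ if $i$ lies below the first or second child of $v$, and $0$ otherwise. For $e = (e_v) \in T := (S^{N-2})^{k-1}$ define points of our chart by
\[
z_i(e) = \sum_v 4^{-|v| - 1}\, h_v(i)\, e_v, \quad i = 1,\dots,k.
\]
These points are distinct. The automorphism group $G$ of the tree has order $2^{k-1}$. It acts freely on $T$, by permuting the $e_v$ and changing their signs, in such a way that the $z_i$ are permuted. Choose $\varrho > 0$ such that the balls $B(z_i(e),5\varrho)$ are disjoint and contained in the unit ball for all $e$. Let
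\[
\ell_i(y) = \min \big\{5,\, \max \set{|\pi(y) - z_i(e)|/\varrho,\; d(y)/(2d_0)}\big\},
\]
with $\ell_i = 5$ where $\pi(y)$ is undefined or outside the chart. Put $\ell = \min_i \ell_i$ and $\xi_i = 1 - \zeta(\ell_i - 2)^p$. For $u \in W$ write $w_i = \xi_i u^+$ and
\[
\Theta(e,u) = \Big(\Psi_1(u),\ \Big(\int w_i^\ps - m,\ \int (\pi - z_i)\, w_i^\ps\Big)_{i=1}^k\Big), \qquad \omega(e,u) = \int \zeta(\ell)\, (u^+)^\ps.
\]

\begin{lemma} \label{L33}
There are $a_1, \eta > 0$ and $\omega_1 \in (0,m/2)$, depending on $k$, with the following property. If $\Theta(e,u) = 0$ and
\begin{equation} \label{3.1}
\D_\lambda(u^-) \le a_1, \qquad \omega(e,u) \le \omega_1,
\end{equation}
then $\Phi(u) \ge c_k$. If in addition $\Phi(u) \le c_k + \eta$ and $\Psi_2(u) \le \delta$, both inequalities in \eqref{3.1} are strict.
\end{lemma}

\begin{proof}
Let $w = u^+$, $a = \D_\lambda(u^-)$, and $\vartheta = \zeta(\ell - 2)$, so that $\vartheta^p + \sum \xi_i = 1$. Then $\Phi(u^-) = m_0/N + a/p$. By convexity,
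\[
|\nabla w_i|^p \le \xi_i\, |\nabla w|^p + (1 - \xi_i)^{1-p}\, |\nabla \xi_i|^p\, w^p \le \xi_i\, |\nabla w|^p + C_k\, w^p.
\]
Applying the Sobolev inequality to $\vartheta w$, we obtain
\[
\norm[p]{\nabla w}^p \ge km + \sum \D_0(w_i) + 2^{-p} S \norm[\ps]{\vartheta w}^p - C_k \norm[p]{w}^p.
\]
Since $\zeta(\ell) = 1$ where $\vartheta > 0$,
\[
\int w^\ps \le km + \ps \int \vartheta^p\, w^\ps \le km + \ps\, \omega_1^{p/N} \norm[\ps]{\vartheta w}^p.
\]
Let $Y = a + \sum \D_0(w_i) + \norm[\ps]{\vartheta w}^p$. Lemma \ref{L21} gives $|\set{w > 0}| \le Ca$. As $w \le \sum w_i + \vartheta w$, Lemma \ref{L22} and H\"older's inequality give $\norm[p]{w}^p \le C_k\, a^\kappa\, Y$. So $\Phi(u) \ge c_k + c\, Y$ when $\omega_1$ and $a_1$ are small.

For the last assertion, consider a sequence of such pairs $(e,u)$ with $\Phi(u) \to c_k$ and $\Psi_2(u) \le \delta$. Then $Y \to 0$, and in particular $a \to 0$. Along a subsequence $e$ converges, and $w_i^\ps$ converges to $m$ times the Dirac mass at some $y \in \overline \Omega$, because $w_i$ is minimizing for $S$. The condition $\Theta = 0$ gives $\pi(y) = z_i$, and $\Psi_2 \le \delta < m$ gives $d(y) < 2d_0$. Thus $\zeta(\ell(y)) = 0$, and $\omega(e,u) \to 0$.
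\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $\eps = Ck^{1-N}$ so that $\Phi \circ \gamma \le c_k + \eps$ for $r \le L/k$. We may assume $\eta < \eps$. Let
\[
\beta(u) = \sum_{i=1}^2 \big[(2\, |\Psi_i(u)|/\delta - 1)^+\big]^2, \qquad \mathcal S = \set{u : c_k + \eta/2 \le \Phi(u) \le c_k + \eps,\ \beta(u) \le 1}.
\]
It suffices to find $u_j \in \mathcal S$ and $\sigma_j \in [0,1]$ with $\Phi'(u_j) + \sigma_j\, \eps \beta'(u_j) \to 0$. Indeed, such a sequence is bounded, because $\beta'(u_j)\, u_j$ is bounded and $\Phi(u) - \Phi'(u)\, u/\ps \ge c \norm[p]{\nabla u}^p$. We then pass to a subsequence along which the coefficients of $\Psi_1'$ and $\Psi_2'$ converge.

Suppose instead that $\norm{\Phi' + \sigma \eps \beta'} \ge 2 \varkappa > 0$ on $\mathcal S$ for all $\sigma \in [0,1]$. By the Hahn-Banach theorem, at each point of $\mathcal S$ there is a unit vector along which both $\Phi$ and $\Phi + \eps \beta$ have derivative less than $-\varkappa$. A partition of unity gives a bounded locally Lipschitz vector field on $W$ along which both functionals are nonincreasing, which vanishes on $\set{\Phi \le c_k + \eta/2}$, and which decreases $\Phi$ at rate at least $\varkappa$ on $\mathcal S \cap \set{\Phi \ge c_k + \eta}$. Since $\beta \circ \gamma = 0$, a nonconstant trajectory starting on the image of $\gamma$ satisfies $\eps \beta \le c_k + \eps - \Phi \le \eps$ and stays in $\mathcal S$. Let $\tilde \gamma$ be $\gamma$ followed by the flow for time $\eps/\varkappa$. Then
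\begin{equation} \label{3.2}
\Phi \circ \tilde \gamma \le \min \set{\Phi \circ \gamma,\, c_k + \eta}, \qquad \Psi_2 \circ \tilde \gamma \le \delta,
\end{equation}
and $\tilde \gamma = \gamma$ for all small $r$.

Let $Z$ be the set of $(x,s)$ with distinct $x_i$ and $s$ in the interior of $J^{k+1}$, and let $P = (T/G) \times (Z/\mathfrak S_k)$. The equivariant map
\[
\Xi_r(e,x,s) = \big(\Theta(e,\tilde \gamma(x,s,r)),\ [g(x_1),\dots,g(x_k)]\big),
\]
where the bracket is the class in $(\R^{N-2})^k$ modulo the diagonal, is a section of a vector bundle over $P$. Its rank is $1 + Nk + (N-2)(k-1) = \dim P$. Let $O_r \subset P$ be the open set where $u = \tilde \gamma(x,s,r)$ satisfies \eqref{3.1} strictly. By \eqref{3.2} and Lemmas \ref{L32} and \ref{L33}, for each $r_0 > 0$ the zeros of $\Xi_r$ in $O_r$, $r_0 \le r \le L/k$, form a compact subset of $P \times [r_0,L/k]$, and there are none for $r = L/k$. By homotopy invariance, the degree mod $2$ of $\Xi_r$ on $O_r$ is $0$ for all $r$.

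We show that it is $1$ for small $r$. At a zero in $O_r$, each of the $k$ separated sets $\set{\ell_i \le 4}$ meets the support of some $V_j$. After relabeling, it meets only that of $V_i$. Since $\omega < m/2$, this support meets $\set{\ell_i < 2}$. So the zeros lie in the region where $|x_i - z_i(e)| \le 5\varrho/2$ for all $i$. There $w_i = s_i V_i$, and as $r \to 0$ the section $\Xi_r$ converges uniformly to
\[
\Big(m_0\, (s_0^\ps - 1),\ \big(m\, (s_i^\ps - 1),\ m\, s_i^\ps (x_i - z_i(e))\big)_{i=1}^k,\ [g(x_1),\dots,g(x_k)]\Big).
\]
The functions $h_v$ form a basis of $\R^k$ modulo constants, so $(e_v') \mapsto [z_1',\dots,z_k']$ is a linear isomorphism. Hence the limit section vanishes exactly when all $s_i = 1$, $x_i = z_i(e)$, and $e_v' = 0$, and these zeros are nondegenerate. The $2^{k-1}$ possible values of $e$ form one orbit of $G$, so there is exactly one zero in $P$. A fixed neighborhood of it lies in $O_r$ for small $r$. The degree is therefore $1$, a contradiction.
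\end{proof}

\begin{remark} \label{R3}
The observation that many interacting bubbles lower the energy, used in Lemma \ref{L32}, is due to Bahri and Coron \cite{BC}. The pairing of collinear configurations with products of spheres indexed by a binary tree is familiar from waist and equipartition problems (see Gromov \cite{G} and Karasev et al.\ \cite{KHA}). It was applied to centers of bubbles in \cite{WZ}.
\end{remark}

\section{A priori estimates} \label{S4}

In this section $u \in W$ is a weak solution of
\begin{equation} \label{4.1}
-\Delta_p\, u = f(x,u) := \lambda\, |u|^{p-2}\, u + K(x)\, (u^+)^{\ps - 1} - (1 - t_1)\, (u^-)^{\ps - 1}, \qquad K = 1 - t_2\, \chi,
\end{equation}
where
\begin{equation} \label{4.2}
t_2 \ge 0, \qquad \tau := |t_1| + t_2 \le \delta, \qquad |\Psi_1(u)| \le \delta, \qquad \Psi_2(u) \le \delta.
\end{equation}
No bound on the energy of $u$ is assumed. We write $v = u^-$ and $a = \D_\lambda(v)$. The constants are now independent of $\delta$, as well as of $u$, $t_1$ and $t_2$.

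\begin{theorem} \label{T4}
If $\delta$ is sufficiently small, the following hold.
\begin{enumroman}
\item We have $a \le C\delta$ and $|\Psi_1(u)| \le C\, (a + \tau)$, and there is an integer $n \ge 0$ such that
\[
c\, a - C \tau \le N \Phi(u) - m_0 - nm \le C\, (a + \tau).
\]
\item For each $\Lambda > 0$ there is $k_0$ such that $\chi u^+ = 0$ whenever $n \le k$ and $a \le \Lambda k^{1-N}$ for some $k \ge k_0$.
\end{enumroman}
\end{theorem}

We use the Harnack inequality \cite{T} and $C^{1,\beta}$ estimates \cite{L} freely. In particular, $u \in C^1(\overline \Omega)$ (see \cite{GV}). We also need the following known results, where $\Gamma(y) = |y|^{-\alpha}$.

\begin{proposition} \label{P4}
\begin{enumroman}
\item {\rm (Zhang \cite{Z}; see also Ciraolo and Gatti \cite{CG} for bounded solutions)} Every positive $C^1$ weak solution of $-\Delta_p\, w = w^{\ps - 1}$ in $\R^N$ is a translate of some $U_\mu$.
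\item {\rm (Kichenassamy and V\'eron \cite{KV})} If $G$ is $p$-harmonic and $G \approx \Gamma$ in a punctured neighborhood of $0$, then there is $A > 0$ such that $G - A\Gamma$ is bounded and $\nabla (G - A\Gamma) = o(|\nabla \Gamma|)$ near $0$.
\item {\rm (Cianchi and Maz'ya \cite{CM})} If $w \in W^{1,p}_{\rm loc}$ and $\Delta_p\, w$ is locally bounded, then $|\nabla w|^{p-2}\, \nabla w \in W^{1,2}_{\rm loc}$.
\end{enumroman}
\end{proposition}

Let $F$ be the primitive of $f$ vanishing at $u = 0$. The tensor $\mathcal T = |\nabla u|^{p-2}\, \nabla u \otimes \nabla u - (|\nabla u|^p/p - F)\, I$ satisfies $\divg \mathcal T = (u^+)^\ps\, \nabla K/\ps$ (see \cite{DMS}). For a ball $B = B(x,r) \Subset \Omega$ with outer normal $\nu$ and a point $x_\ast$, this gives the Pohozaev identity
\begin{multline} \label{4.3}
\Po_B(u) := \int_{\partial B} \big[\mathcal T \nu \cdot (y - x_\ast) + b\, u\, |\nabla u|^{p-2}\, \partial_\nu u\big]\\
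= \lambda \int_B |u|^p + \frac{1}{\ps} \int_B (y - x_\ast) \cdot \nabla K\, (u^+)^\ps.
\end{multline}
If $r$ is small, we can give the last integral either weak sign while keeping $|x_\ast - x| \le 2r$. Indeed, if $\nabla K \not\equiv 0$ in $B$, take $x_\ast = x \pm 2r\, \nabla d(x)$.

Testing \eqref{4.1} with $v$ gives $a = (1 - t_1) \int v^\ps - m_0^{p/N} (\int v^\ps)^{p/\ps}$. Hence
\begin{equation} \label{4.4}
a \le C\delta, \qquad c\, a - C\tau \le \Psi_1(u) \le C\, (a + \tau).
\end{equation}
So Lemma \ref{L21} applies, and $\Omega_+ = \set{u > 0}$ satisfies $|\Omega_+| \le Ca$. For small $\delta$, the number $(1 + \delta)(m_0 + \delta)^{p/N}$ is below $S$ by a fixed amount. Testing with $v^{1 + \eps}$ for a small $\eps > 0$ then bounds $v$ in some $L^q$ with $q > \ps$, and Moser iteration bounds it in $L^\infty$. Comparison with the torsion function gives
\begin{equation} \label{4.5}
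u \ge - Cd, \qquad -\Delta_p\, u \ge - C d^{p-1}.
\end{equation}

\begin{lemma} \label{L43}
For each $\Lambda \ge 1$ there is $c_\Lambda > 0$ such that, if $u \ge h$ on $B(x,r) \subset \Omega$ and $c_\Lambda h \ge d(x)$, then $u \ge c_\Lambda h \min \set{1,d/r}$ in $\Omega \cap B(x,\Lambda r)$.
\end{lemma}

\begin{proof}
Suppose that $B(z,\varrho) \subset \Omega$ and $u \ge h'$ on $B(z,\varrho/8)$. Let $\psi$ be the multiple of $|y - z|^{-2\alpha} - \varrho^{-2\alpha}$ that equals $h'$ for $|y - z| = \varrho/8$. In $\Omega \cap \set{\varrho/8 < |y - z| < 2\varrho}$ we have $\Delta_p\, \psi \ge c\, h'^{p-1} \varrho^{-p}$. Also $\psi \le 0$ on $\partial \Omega$, and $\psi \le - ch'$ for $|y - z| = 2\varrho$. If $h' \ge C d(z)$, then \eqref{4.5} and the comparison principle give $u \ge \psi$ in this region. So $u \ge c\, h' (1 - |y - z|/\varrho)$ in $B(z,\varrho)$.

Given $y \in \Omega \cap B(x,\Lambda r)$, apply this along a chain of at most $C_\Lambda$ overlapping balls with radii comparable to $r$. The first is centered at $x$, and the last is either centered at $y$ or contains $y$ and touches $\partial \Omega$ at $\pi(y)$. Such a chain exists because $\Omega$ is smooth and connected.
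\end{proof}

We measure the size of $u$ away from its peaks by
\[
H(x) = d(x) + \Big(\inf_{B(x,d(x)/2)} u\Big)^+, \qquad \sigma(x) = \frac{H(x)}{d(x)}.
\]
Lemma \ref{L43} has the following consequences.
\begin{itemize}
\item[(H1)] If $u \ge h$ on $B(y,r) \subset \Omega$, with $r \ge d(x)/\Lambda$ and $|y - x| \le \Lambda d(x)$, then $h \le C_\Lambda H(x)$. In particular, $H \approx H(x)$ on $B(x,d(x)/2)$.
\item[(H2)] If $\sigma(x) \ge C_\Lambda$, then $u \ge c_\Lambda\, \sigma(x) \min \set{d,d(x)}$ in $\Omega \cap B(x,\Lambda d(x))$.
\end{itemize}
If $u \ge h > 0$ in a ball, then $-\Delta_p\, u \ge \frac{1}{2}\, h^{\ps - p}\, u^{p-1}$ there, so $\frac{1}{2}\, h^{\ps - p}$ is at most the first eigenvalue of the ball. Thus
\begin{equation} \label{4.6}
H \le C d^{-b}, \qquad H^p + H^\ps \le C \sigma^p.
\end{equation}
Below, $R$ is a large constant depending only on $N$ and $p$.

\begin{lemma} \label{L44}
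If $\delta$ is small, there are balls $B_i = B(x_i,r_i)$, $1 \le i \le n$ with $n \ge 0$, such that $u(x_i) > 0$ and, with $\mu_i = u(x_i)^{-1/b}$:
\begin{enumroman}
\item $R\mu_i \le 8 r_i \le d(x_i)/4$, and the balls $4B_i$ are disjoint;
\item $\frac{1}{2}\, U_{\mu_i}(\cdot - x_i) \le u \le 2\, U_{\mu_i}(\cdot - x_i)$ in $8B_i$;
\item $u \le CH$ in $\Omega \setminus \bigcup B_i$.
\end{enumroman}
\end{lemma}

\begin{proof}
For a critical point $x$ of $u$ with $u(x) > 0$, let $\mu = \mu(x) = u(x)^{-1/b}$. Let $\rho(x)$ be the largest $\rho \le d(x)/4$ such that $\frac{1}{2} \le u/U_\mu(\cdot - x) \le 2$ in $B(x,\rho)$. Call $x$ a \emph{peak} if $\rho(x) \ge R\mu(x)$, and put $h(x) = U_\mu(\rho(x))$.

\smallskip
\emph{Step 1. There is $C_0$ such that, for small $\delta$, if $B(y,r) \subset \Omega$ and $u(y) \ge C_0\, r^{-b}$, then $B(y,r)$ contains a peak with $\mu \le r$.}

Otherwise take counterexamples with $\delta \to 0$ and $r^b u(y) \to \infty$, and rescale $u$ about a maximum point of $(r/2 - |\cdot - y|)^b\, u$ in $B(y,r/2)$. In view of \eqref{4.5}, a subsequence converges in $C^1_{\rm loc}$ to a bounded positive solution of $-\Delta_p\, w = w^{\ps - 1}$ in $\R^N$. By Proposition \ref{P4}$(i)$ this is a bubble. Its center is a limit of local maxima of the rescaled functions, and these are eventually peaks.

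\smallskip
\emph{Step 2. For small $\delta$, $h(x) \le CH(x)$ at every peak.}

Otherwise take a sequence of solutions and peaks with $\delta \to 0$ and $h(x)/H(x) \to \infty$. Write $\mu, \rho, h$ for the values at $x$. By (H1), $\rho/d(x) \to 0$. By Lemma \ref{L43}, for each $L$ we eventually have
\begin{equation} \label{4.7}
u \ge c_L\, h \quad \text{in } B(x,L\rho).
\end{equation}
If there is a peak $x' \in B(x,\Lambda \rho)$ with $\rho(x') < \rho/2$, replace $x$ by $x'$ and repeat. The process stops because $u$ is bounded, and it moves $x$ by at most $2\Lambda \rho$. By \eqref{4.7} and (H1), it reduces $h/H$ by at most a factor depending on $\Lambda$. Letting $\Lambda \to \infty$ slowly, we may therefore assume in addition that, for each $L$, eventually
\begin{equation} \label{4.8}
\rho(x') \ge \rho/2 \quad \text{for all peaks } x' \in B(x,L\rho).
\end{equation}
We will show that $u/U_\mu(\cdot - x) \to 1$ uniformly on $B(x,(1 + c)\rho)$ along a subsequence. This contradicts the maximality of $\rho$.

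Suppose first that $\rho/\mu$ is bounded, so that $h \approx \rho^{-b}$. If $u/h$ were unbounded in $B(x,L\rho)$, Step 1 would give a peak $x' \in B(x,2L\rho)$ with $\mu(x') = o(\rho)$. By \eqref{4.8}, $u = o(\rho^{-b})$ at distance $\rho/2$ from $x'$, contrary to \eqref{4.7}. So $\mu^b\, u(x + \mu\, \cdot)$ converges in $C^1_{\rm loc}$ to a positive entire solution with value $1$ and gradient $0$ at the origin. This solution is $U$, as required.

Suppose now that $\rho/\mu \to \infty$. Again $\mu^b\, u(x + \mu\, \cdot) \to U$. Let $y_0 \in \partial B(x,\rho)$. If $u \ge C_0\, (\eps \rho)^{-b}$ somewhere in $B(y_0,\eps \rho)$, there is a peak $x' \in B(y_0,2\eps \rho)$ with $\mu' = \mu(x') \le \eps \rho$. Then \eqref{4.7} and \eqref{4.8} give
\[
2h \ge u(y_0) \ge \tfrac{1}{2}\, U_{\mu'}(2\eps \rho) \ge c\, \eps^{-\alpha}\, U_{\mu'}(\rho/2) \ge c\, \eps^{-\alpha}\, h,
\]
which is false for a small fixed $\eps$. So $u \le C\rho^{-b}$ in $B(y_0,\eps \rho)$, and $u \le Ch$ in $B(y_0,\eps \rho/2)$ by the Harnack inequality. Consequently $u(x + \rho\, \cdot)/h$ converges in $C^1_{\rm loc}(B_{1 + \eps/2} \setminus \set{0})$ to a $p$-harmonic function $G \approx \Gamma$.

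By \eqref{4.7}, $u$ is positive and $p$-superharmonic in $B(x,L\rho)$. Comparing it with radial $p$-harmonic functions in $L\mu < |y - x| < L\rho$ and letting $L \to \infty$, we get $G \ge \Gamma$. Integrating \eqref{4.1} over $B(x,\rho)$ and using dominated convergence, we see that $G$ and $\Gamma$ have the same flux through $\partial B_1$; the contribution of $\lambda u^{p-1}$ is $O(\rho^p)$. By Proposition \ref{P4}$(ii)$, $G - \Gamma$ is bounded near $0$.

Assume $G \not\equiv \Gamma$. As $\nabla \Gamma \ne 0$, the strong comparison principle gives $G > \Gamma$. Let $A_0 = \min_{\partial B_1} (G - \Gamma) > 0$. Comparison with $t\Gamma + A_0$, $t \nearrow 1$, gives $G - \Gamma \ge A_0$ in $B_1 \setminus \set{0}$. Set $Z_s = (G - \Gamma)(s\, \cdot)$. Both $\Gamma$ and $\Gamma + s^\alpha Z_s$ are $p$-harmonic. So, along a sequence $s \to 0$, $Z_s$ converges in $C^1_{\rm loc}(\R^N \setminus \set{0})$ to a bounded solution $Z \ge A_0$ of the $p$-Laplace equation linearized at $\Gamma$. The radial solutions of that equation are spanned by $1$ and $\Gamma$, so the spherical mean of $Z$ is a constant $A \ge A_0$.

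Let $\Po^0_s$ be the boundary integral in \eqref{4.3} over $\partial B_s$, with $x_\ast = 0$ and $F = 0$. Then $\Po^0_1(\Gamma) = 0$, and the derivative of $\Po^0_1$ at $\Gamma$ in the direction $Z$ involves only the spherical means of $Z$ and $\partial_\nu Z$. Hence
\begin{equation} \label{4.9}
\Po^0_s(G) = s^{-\alpha}\, \Po^0_1(\Gamma + s^\alpha Z_s) \to - b\, \alpha^{p-1}\, |\partial B_1|\, A < 0.
\end{equation}
On the other hand, apply \eqref{4.3} in $B(x,s\rho)$ with $x_\ast$ chosen to make the right side nonnegative. Dividing by $h^p \rho^{N-p}$ and passing to the limit gives
\[
\Po^0_s(G) \ge - 2s\, \Big|\int_{\partial B_s} \big(|\nabla G|^{p-2}\, \partial_\nu G\, \nabla G - \tfrac{1}{p}\, |\nabla G|^p\, \nu\big)\Big|.
\]
The integral does not depend on $s$, so this contradicts \eqref{4.9}. Thus $G = \Gamma$, and $u/U_\mu(\cdot - x) \to 1$ near $\partial B(x,\rho)$, which is all that is needed to contradict the maximality of $\rho$.

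\smallskip
\emph{Step 3. Choice of the balls.}

If $x, x'$ are peaks and $|x' - x| \le \rho(x)$, then $u(x') \le 2\, U_{\mu(x)}(x' - x)$ gives $\mu(x') \ge c\, (\mu(x) + |x' - x|)$. For large $R$ this implies $|x' - x| \le \rho(x')$, and by symmetry $|x' - x| \le C \min \set{\mu(x),\mu(x')}$. Take a maximal family of peaks with $|x_i - x_j| > \max \set{\rho(x_i),\rho(x_j)}$ for $i \ne j$. It is finite since $u$ is bounded. With $r_i = \rho(x_i)/8$, properties $(i)$ and $(ii)$ hold, and every peak lies in some $\frac{1}{2} B_i$.

Let $y \notin \bigcup B_i$ and $r = \dist(y,\set{x_1,\dots,x_n} \cup \partial \Omega)$. To prove $(iii)$ we may assume that $u(y)/d(y)$ is large. There is no peak in $B(y,r/2)$, so $u \le Cr^{-b}$ in $B(y,r/4)$ by Step 1. The Harnack inequality for $u + Cd(y)$ gives $u \ge c\, u(y)$ in $B(y,r/8)$. If $r \ge d(y)/4$, we conclude by (H1). Otherwise $r = |y - x_i|$ for some $i$, and Lemma \ref{L43} gives $u \ge c\, u(y)$ on $\partial B_i$. There $u \le C h(x_i) \le CH(y)$ by Step 2 and (H1).
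\end{proof}

The number $e_i = (\mu_i/r_i)^\alpha$ measures the interaction of the $i$th bubble with its surroundings. We now bound the total interaction, including that of bubbles arbitrarily close to $\partial \Omega$. Let $\Omega_+' = \Omega_+ \setminus \bigcup B_i$.

\begin{lemma} \label{L45}
We have $\displaystyle \int_{\Omega_+'} u^\ps + \sum_{i=1}^n e_i \le Ca$.
\end{lemma}

\begin{proof}
Let $\Sigma = \int_{\Omega_+} \sigma^p$, which is finite since $u \in C^1(\overline \Omega)$. We first show that
\begin{equation} \label{4.10}
\int_{\Omega_+'} \big(|\nabla u|^p + u^p + u^\ps\big) \le C\, (a + \Sigma).
\end{equation}
For the last two terms this follows from Lemma \ref{L44}$(iii)$ and \eqref{4.6}. By (H2) there is $L$ such that $u$ is positive, hence $p$-superharmonic, in $B(x,d(x))$ whenever $\sigma(x) > L$. For such $x$, Caccioppoli's inequality for $\min \set{u,CH(x)}$ gives
\[
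\int_{\Omega_+' \cap B(x,d(x)/2)} |\nabla u|^p \le C \sigma(x)^p\, d(x)^N \le C \int_{B(x,d(x)/10)} \sigma^p.
\]
By the Vitali covering lemma, the contribution of $\set{\sigma > L}$ is at most $C\Sigma$.

On $\Omega_+' \cap \set{\sigma \le L}$ we have $u < L' \varphi$ for a constant $L'$. Test \eqref{4.1} with $(\min \set{\varphi + u,\varphi - u/L'})^+$. By \eqref{4.5} and Lemma \ref{L21},
\[
\frac{1}{L'} \int_{\set{0 < u < L' \varphi}} |\nabla u|^p \le C \int_{\set{0 < u < L' \varphi}} |\nabla u|^{p-1} + Ca.
\]
Young's inequality and $|\Omega_+| \le Ca$ complete the proof of \eqref{4.10}.

Next let $\psi = \dist(\cdot,\Omega \setminus \Omega_+)$ and $\Pi = \int_{\partial \Omega} \psi\, |\nabla u|^p$. Let $Y_0$ be $\psi$ times a smooth extension of the outer normal of $\partial \Omega$ supported in $\set{d < d_0/2}$. Put
\[
Y = Y_0 + \sum_i \big(1 - \zeta(|\cdot - x_i|/r_i)\big) \big(Y_0(x_i) - Y_0\big).
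\]
This field is uniformly Lipschitz, is constant on each $B_i$, and vanishes in $\Omega \setminus \Omega_+$ and wherever $K \ne 1$. Integrating $\divg \mathcal T$ against it and using \eqref{4.10}, we get
\begin{equation} \label{4.11}
\frac{p-1}{p}\, \Pi = \int_{\Omega_+'} \mathcal T : DY \le C\, (a + \Sigma).
\end{equation}
Let $\eps > 0$ be small and $x \in \Omega_+$. If $d(x) \ge \eps \psi(x)$, then $\Omega \cap B(x,2d(x)/\eps)$ contains a point where $u \le 0$, so $\sigma(x) \le C_\eps$ by (H2). If $d(x) < \eps \psi(x)$, then $d(x) \le 2 \eps\, \psi(\pi(x))$, and (H2) with $\Lambda = 2$ gives $\sigma(x) \le C + C\, |\nabla u(\pi(x))|$. Integrating along the normals,
\[
\Sigma \le C_\eps\, |\Omega_+| + C \eps\, \Pi.
\]
For a small fixed $\eps$, this and \eqref{4.11} give $\Sigma \le Ca$.

Finally, the flux of $-|\nabla u|^{p-2}\, \nabla u$ through $\partial B(x_i,r)$, $r_i \le r \le 2r_i$, is at least $\frac{1}{2} \int_{B_i} u^{\ps - 1} \ge c\, \mu_i^b$. By H\"older's inequality, $\int_{2B_i \setminus B_i} |\nabla u|^p \ge c\, e_i$. The lemma now follows from \eqref{4.10}.
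\end{proof}

The essential feature of the next lemma is that the error in the lower bound is of higher order than $e_i$.

\begin{lemma} \label{L46}
For each $i$,
\[
- C \Big(e_i^{N/(N-p)} + \int_{B_i} u^p\Big) \le \int_{B_i} u^\ps - m \le C \Big(e_i + \int_{2B_i} \big(u^p + t_2\, \chi\, u^\ps\big)\Big).
\]
\end{lemma}

\begin{proof}
Replace $u$ by $\mu_i^b\, u(x_i + \mu_i\, \cdot)$, and let $\rho = r_i/\mu_i$ and $\langle x \rangle = 1 + |x|$. Then $e_i = \rho^{-\alpha}$, and
\[
-\Delta_p\, u = (1 + \epsilon)\, u^{\ps - 1} \ \text{ in } B_{8\rho}, \qquad \epsilon = K - 1 + \lambda \mu_i^p\, u^{p - \ps}.
\]
Define
\[
w = u^{-1/b}, \quad X = |\nabla w|^{p-2}\, \nabla w, \quad Q(\xi) = b^{1-p} + \frac{N}{p'}\, |\xi|^{p'}, \quad P = \frac{Q(X)}{w}, \quad \epsilon' = \frac{b^{1-p}\, \epsilon}{w}.
\]
A direct computation gives
\begin{equation} \label{4.12}
\divg X = P + \epsilon', \qquad u^\ps = w^{-N} = P^N Q(X)^{-N}.
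\end{equation}
For $u = U$, $P$ is constant and $X = Px/N$, so $m = N^N \int_{\R^N} Q^{-N}$. Lemma \ref{L44}$(ii)$ and interior gradient estimates give
\[
w \approx \langle x \rangle^{p'}, \qquad |X| \le C \langle x \rangle, \qquad P + |\epsilon'| \le C \quad \text{in } B_{4\rho}.
\]

\emph{Lower bound.} Let $\mathcal C$ be the set of $x \in B_\rho$ at which $\nabla w \ne 0$ and the tangent plane of $w$ lies below $w$ in $B_\rho$. For $|\xi| \le c \rho^{p' - 1}$, the minimum of $w - \xi \cdot x$ over $\overline{B}_\rho$ is attained in the interior, since $R$ is large. So $X(\mathcal C) \supset B_{c\rho} \setminus \set{0}$. Where $\nabla w \ne 0$, $w$ is $C^2$ and $DX = \mathbb A\, D^2 w$, with $\mathbb A$ symmetric, positive definite, and of bounded condition number. On $\mathcal C$ the eigenvalues of $DX$ are therefore nonnegative, and $N^N \det DX \le (\divg X)^N$. The area formula yields
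\[
m - C \rho^{-N/(p-1)} \le \int_{\mathcal C} (\divg X)^N Q(X)^{-N} = \int_{\mathcal C} u^\ps (1 + \epsilon'/P)^N.
\]
On $\mathcal C$ we have $|x|\, |\nabla w| \ge w - 1$, and so $P \ge c$. Hence $(1 + \epsilon'/P)^N \le 1 + C \epsilon^+$, where $\epsilon^+ \le \lambda \mu_i^p\, u^{p - \ps}$. Scaling back gives the lower bound.

\emph{Upper bound.} Let $\Delta = e_i + \int_{B_{2\rho}} |\epsilon|\, u^\ps$. By Proposition \ref{P4}$(iii)$, $X \in W^{1,2}_{\rm loc}$. Let $E = DX - \frac{1}{N} (\divg X)\, I$. Where $X \ne 0$, $E$ is conjugate to a symmetric matrix by $\mathbb A^{1/2}$, and $E = 0$ a.e.\ on $\set{X = 0}$. So $\tr E^2 \ge c\, |E|^2$ a.e. Since $\nabla Q(X) = N \nabla w$,
\begin{equation} \label{4.13}
w\, \nabla P = N E^T \nabla w + \epsilon'\, \nabla w.
\end{equation}
For compactly supported Lipschitz $\phi$, the identity
\[
\int \phi \tr E^2 + \int \nabla \phi \cdot EX = \frac{N-1}{N} \int \divg X\, \divg (\phi X)
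\]
holds for smooth fields, hence for $W^{1,2}$ fields. Insert \eqref{4.12}, integrate the term containing $P$ by parts, and use \eqref{4.13}. Take $\phi = w^{1-N} \psi^2$ with $\psi = 1 - \zeta(|x|/\rho)$. The terms containing $\nabla w \cdot EX$ cancel, and we are left with
\[
\int w^{1-N} \psi^2 \tr E^2 \le 2 \int w^{1-N} \psi\, |\nabla \psi|\, |E|\, |X| + C \int_{B_{2\rho}} w^{1-N} |\epsilon'|.
\]
Since $\int w^{1-N} |\nabla \psi|^2 |X|^2 \le C\rho^{-\alpha}$, it follows that $\int_{B_\rho} w^{1-N} |E|^2 \le C\Delta$.

Let $P_0 \approx 1$ and $\xi_0$ be the means of $P$ and $X$ over $B_1$, and put $X_0 = P_0\, x/N + \xi_0$ and $Y = X - X_0$. For $s > N$, Poincar\'e's inequality in $B_1$ and Hardy's inequality along rays give
\[
\int_{B_\rho} \langle x \rangle^{-s}\, |z|^2 \le C \int_{B_\rho} \langle x \rangle^{2-s}\, |\nabla z|^2
\]
for all $z$ with mean zero over $B_1$, uniformly in $\rho \ge 1$. Now $\langle x \rangle |\nabla P| \le C\, (|E| + |\epsilon'|)$ by \eqref{4.13}, and $DY = E + \frac{1}{N} (P - P_0 + \epsilon')\, I$. Taking $s = Np'$ and then $s = Np' + 2$, we find that
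\[
\mathcal R := \langle x \rangle^{-Np'} \big(|P - P_0|^2 + \langle x \rangle^{-2}\, |Y|^2\big) \quad \text{satisfies} \quad \int_{B_\rho} \mathcal R \le C\Delta.
\]
Write $Q_0 = Q(X_0) \approx \langle x \rangle^{p'}$. We claim that
\begin{align*}
u^\ps & \le P_0^N Q_0^{-N} + N P_0^{N-1} Q_0^{-N} (P - P_0) - N P_0^N Q_0^{-N-1}\, \nabla Q(X_0) \cdot Y + C \mathcal R\\
& = P_0^N Q_0^{-N} + N P_0^{N-1} \big[\divg (Q_0^{-N}\, Y) - \epsilon'\, Q_0^{-N}\big] + C \mathcal R.
\end{align*}
Where $|Y| \le c \langle x \rangle$, the inequality follows from \eqref{4.12}, the convexity bound $Q(X) \ge Q_0 + \nabla Q(X_0) \cdot Y$, and Taylor's formula. Elsewhere all its terms are $O(\mathcal R)$. Integrate over $B_\rho$. The first term contributes at most $m$, the divergence at most $C \rho^{N - Np'} \le C e_i$, and the rest at most $C\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
$(i)$ The first two bounds are in \eqref{4.4}. Let $n$ be as in Lemma \ref{L44}. Since $U_\mu(r)^p \le C r^{p-N} (\mu/r)^{\alpha \theta}$ and $\alpha \theta < p$, we have $\int_{2B_i} u^p \le C r_i^p\, e_i^\theta$. Also $\sum r_i^N \le C\, |\Omega_+| \le Ca$. By H\"older's inequality, $\theta > 1 - p/N$, and Lemma \ref{L45},
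\[
\sum_i \int_{2B_i} u^p \le C \Big(\sum_i r_i^N\Big)^{p/N} \Big(\sum_i e_i\Big)^\theta \le C a^{1 + \kappa}.
\]
Summing Lemma \ref{L46} over $i$ and using Lemma \ref{L45} and \eqref{4.2}, we obtain
\begin{equation} \label{4.14}
- C a^{1 + \kappa} \le \int_\Omega (u^+)^\ps - nm \le C\, (a + \tau).
\end{equation}
Testing \eqref{4.1} with $u$ gives $N\Phi(u) = \int |u|^\ps + O(\tau)$. Now $(i)$ follows from \eqref{4.4} and \eqref{4.14} when $\delta$ is small.

$(ii)$ It suffices to show that $d(x_i) < d_0/2$ for all $i$ when $k$ is large. Indeed, $u$ is then uniformly bounded in $\set{d \ge 3d_0/4}$, hence uniformly Lipschitz near $\set{d \ge d_0}$. Since $|\set{u \ge -\varphi}| \le Ca$, it is negative on $\set{d \ge d_0}$.

Suppose, along a sequence $k \to \infty$, that $d(x_1) \ge d_0/2$. Let $\Omega' = \set{d \ge d_0/8}$ and $z = (\varphi - v)^+$. Lemma \ref{L21} gives $\norm[p]{\nabla z}^p \le Ca$, so by the Sobolev inequality
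\begin{equation} \label{4.15}
|\Omega' \cap \set{u \ge - \varphi/2}|^{1/N} \le C a^{1/(N-p)} = O(k^{-1 - 1/\alpha}).
\end{equation}

\emph{Step 1. An annulus without centers.} Let $r_- = k^{-1 - 1/(2\alpha)}$, $r_+ = k^{-1/(4\alpha)}$, and $\eps = 1/(4l)$, where $l$ is a large integer depending only on $\alpha$. We claim that, for large $k$, there are a center $x = x_i \in B(x_1,r_+)$ and $r \in [r_-,r_+]$ such that $\set{r < |y - x| < (1 + \eps)\, r}$ contains no $x_j$.

Otherwise, consider a ball $B(x_i,\varrho) \subset B(x_1,r_+)$ with $\eps \varrho \ge r_-$. For each $j = 1,\dots,l$ there is a center at distance between $3j\eps \varrho$ and $(3j + 1)\, \eps \varrho$ from $x_i$. So the ball contains $l$ disjoint balls of radius $\eps \varrho$ about centers. Iterating from $B(x_1,r_+)$ gives
\[
n \ge l^{-1}\, (r_+/r_-)^{\log l/\log 4l}.
\]
Since $r_+/r_- = k^{1 + 1/(4\alpha)}$, this exceeds $k$ when $l$ and then $k$ are large. The claim is proved.

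\emph{Step 2. On the annulus, $u$ is almost a negative constant.} Testing \eqref{4.1} with $\phi \min \set{v/t,1}$, $\phi \ge 0$, and letting $t \to 0$ shows that
\[
-\Delta_p\, (-v) = f(x,-v) + \mathfrak m,
\]
where $\mathfrak m$ is a nonnegative measure supported in $\set{u = 0}$. Testing this with $z$ and using Lemma \ref{L21} gives $\int \varphi\, d\mathfrak m \le Ca$. So $\mathfrak m(\Omega') = o(r^{N-p})$. The functions $-v(x + r\, \cdot)$ are uniformly bounded, and their $p$-Laplacians tend to $0$ locally in total variation. A subsequence therefore converges in $W^{1,p}_{\rm loc}(\R^N)$ to a bounded entire $p$-harmonic function. This is a constant $-A$, and $A \ge c$ by \eqref{4.15}.

Also by \eqref{4.15}, the balls $B_j$ that meet $B(x,2r)$ have radii $o(r)$. Hence $u(x + r\, \cdot)$ is bounded on compact subsets of $\set{1 < |y| < 1 + \eps}$, and it converges there to $-A$ in $C^{1,\beta}_{\rm loc}$ for some $\beta > 0$.

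\emph{Step 3. Comparison of two Pohozaev identities.} Let $B = B(x,(1 + \eps/2)\, r)$, and fix a constant $C_1 > 1 + \sup v$. By minimization, solve
\[
-\Delta_p\, \bar u = f\big(y,\max \set{-C_1,\min \set{\bar u,-v}}\big) \ \text{ in } B, \qquad \bar u = u \ \text{ on } \partial B.
\]
The right side is bounded and $r \to 0$, so $\bar u \to -A$ and $r \nabla \bar u \to 0$ uniformly in $\overline B$ by \cite{L}. On $\set{\bar u > u}$ we have $\Delta_p\, \bar u = \Delta_p\, u$, so this set is empty. Thus $\bar u \le -v$, and $\bar u$ solves \eqref{4.1} in $B$.

On $\partial B$ the functions $u$ and $\bar u$ have the same values and tangential derivatives, and $\partial_\nu u \le \partial_\nu \bar u$. Regard the integrand of $\Po_B$ as a function of $\mathfrak j = |\nabla u|^{p-2}\, \partial_\nu u$, with these data fixed. Its derivative is $(y - x_\ast) \cdot \nabla u + b\, u$, which is at most $-c$ between the two values of $\mathfrak j$ in question. Since $f$ is increasing in $u$,
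\[
\Po_B(u) - \Po_B(\bar u) \ge c \int_{\partial B} \big(\mathfrak j(\bar u) - \mathfrak j(u)\big) = c \int_B \big(f(y,u) - f(y,\bar u)\big) \ge c\, q,
\]
where $q = \int_B f(y,u^+) > 0$. Choose $x_\ast$ so that the last integral in \eqref{4.3} is nonpositive. Then
\begin{equation} \label{4.16}
c\, q \le \lambda \int_B \big(|u|^p - |\bar u|^p\big) \le \lambda \int_B (u^+)^p.
\end{equation}
However, $u^+ \in W^{1,p}_0(B)$, and testing with $\min \set{u^+,t}$ gives $|B \cap \set{u > t}| \le C\, (q\, t^{1-p})^{N/(N-p)}$. It follows that $\int_B (u^+)^{p-1} \le C r^p q$. Also $\int_B (u^+)^{\ps - 1} \le 2q$. Since $p - 1 < p < \ps - 1$, interpolation yields $\int_B (u^+)^p = o(q)$, contradicting \eqref{4.16}.
\end{proof}

\begin{remark} \label{R4}
The proof of Lemma \ref{L44} follows the scheme of Schoen's blow-up analysis (see Li \cite{Li}). For positive solutions of the critical $p$-Laplace equation, related Pohozaev arguments and Harnack inequalities are in Qin and Zhang \cite{QZ} and in \cite{Z}. The lower bound in Lemma \ref{L46} adapts the contact set argument in Cabr\'e \cite{C}. The upper bound uses the vector field identity of Serrin and Zou \cite{SZ}, in the form used by Ou \cite{O}.
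\end{remark}

\section{Proof of Theorem \ref{T1}}

We use the global compactness theorem of Mercuri and Willem \cite{MW}. Combined with Proposition \ref{P4}$(i)$, it gives the following: if $w_j \rightharpoonup 0$ in $W$, $\Phi_0'(w_j) \to 0$, and $w_j^- \to 0$ in $L^\ps$, then along a subsequence $\int |\nabla w_j|^p$ and $\int |w_j|^\ps$ converge to the same integer multiple of $m$.

Fix $\delta$ so small that Theorem \ref{T4} holds, the quantity $N\Phi(u) - m_0 - nm$ there lies in $(-m/2,m/2)$, and $(1 + \delta)(m_0 + \delta)^{p/N} < S$. Let $k$ be a large power of $2$, and take $t_1$, $t_2$ and $(u_j)$ from Theorem \ref{T3}. Along a subsequence, $u_j \rightharpoonup u$ and $\nabla u_j \to \nabla u$ a.e., and $u$ solves \eqref{4.1}.

By the concentration-compactness principle, and by testing with $u_j^-$ times cutoff functions, any atom of the limit of $(u_j^-)^\ps$ has mass at least $(1 + \delta)^{-N/p}\, m > m_0 + \delta$. So there is none, and $u_j^- \to u^-$ in $L^\ps$. In particular $\Psi_1(u_j) \to \Psi_1(u)$, and \eqref{4.2} holds with $\tau \le Ck^{1-N}$.

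Let $w_j = u_j - u$. Then $w_j^- \to 0$ in $L^\ps$, since $w_j^- \le u_j^- + |u|$ and $w_j \to 0$ a.e. The Br\'ezis-Lieb splitting of the functional and of its derivative (see \cite{MW}) gives
\[
\Phi(u_j) = \Phi(u) + \Phi_0(w_j) + o(1), \qquad -\Delta_p\, w_j - K\, |w_j|^{\ps - 2}\, w_j \to 0 \ \text{ in } W^\ast.
\]
Hence $w_j \to 0$ strongly away from finitely many points $y_i \in \overline \Omega$. Cut $w_j$ off near $y_i$ and multiply it by $K(y_i)^{1/(\ps - p)}$. The result satisfies the hypotheses of the compactness theorem. So there are integers $l_i \ge 0$ such that
\[
\lim \Phi_0(w_j) = \sum_i l_i\, \Phi_0\big(K(y_i)^{-1/(\ps - p)}\, U\big), \qquad m \sum_i l_i\, \chi(y_i) \le \delta.
\]
Each value of $\Phi_0$ in the first sum lies between $m/N - C t_2\, \chi(y_i)$ and $m/N$. With $n_k = k - \sum l_i$, the bounds on $\lim \Phi(u_j)$ in Theorem \ref{T3} give
\begin{equation} \label{5.1}
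0 < N\Phi(u) - m_0 - n_k\, m \le Ck^{1-N}.
\end{equation}

By the choice of $\delta$, the integer $n$ of Theorem \ref{T4} equals $n_k$ for large $k$, so $0 \le n \le k$. Theorem \ref{T4}$(i)$ and \eqref{5.1} give $a + |\Psi_1(u)| \le Ck^{1-N}$. For large $k$ we therefore have $|\Psi_1(u)| < \delta/2$, and so $t_1 = 0$. Moreover, $\chi u^+ = 0$ by Theorem \ref{T4}$(ii)$. Thus $u_k := u$ solves problem \eqref{1.2}, and \eqref{5.1} is \eqref{1.5}.

The remainders of $N\Phi(u_k) - m_0$ modulo $m$ are positive and tend to $0$. Hence the energies $\Phi(u_k)$ take infinitely many values, and Theorem \ref{T1} is proved.

Finally, $u_k^- \ne 0$, and a nonzero positive part of a solution satisfies $\int (u^+)^\ps \ge m_0$. So \eqref{4.14} shows that $u_k$ changes sign exactly when $n_k \ge 1$, as stated in the introduction.

\end{document}
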